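\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\law}{law}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\II}{\mathcal I}
\newcommand{\CC}{\mathcal C}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The pigeonhole rate for individual lattice orbits in homogeneous spaces}
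\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a lattice in a semisimple real algebraic group $G$, and let $H<G$ be a simple subgroup of real rank one acting irreducibly on $\g/\h$. Counting points gives a limit to how fast a $\Gamma$-orbit can fill $G/H$. We prove that this limit is attained, along a sequence of radii, by \emph{every} dense orbit when $\Gamma$ is arithmetic, and by all but countably many orbits when $\Gamma$ is arbitrary. We assume neither a Diophantine condition nor temperedness. This determines the exponent with which each such orbit approximates almost every point. As an application, for every irrational indefinite quadratic form $Q$ in at least three variables and every $\xi\in\R$, the inequality $0<Q(v)-\xi<\|v\|^{-1/16+\eps}$ has infinitely many integer solutions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

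\section{Introduction}

Let $G$ be a connected semisimple real algebraic group and $\Gamma<G$ a lattice. Throughout, $H<G$ is a proper connected simple subgroup of real rank one whose adjoint action on $\g/\h$ is irreducible. In particular $H$ is a maximal connected subgroup. Examples are $\SO(n-1,1)^\circ<\SL_n(\R)$, $\SO(n,1)^\circ<\SO(n+1,1)^\circ$, a rank one group inside its complexification, and the diagonal in $H\times H$.

Fix a Cartan involution preserving $\h$, with maximal compact subgroup $K$, and put $o=K\in G/K$. Scale the Killing metric on $G/K$ so that the simple restricted root $\alpha$ of $H$ has length one. Let $|g|$ be the distance from $o$ to $go$, and write $S_T=\{g\in S:|g|\le T\}$ for $S\subset G$. With $m_\alpha,m_{2\alpha}$ the root multiplicities of $H$, put
\[
\delta=m_\alpha+2m_{2\alpha},\qquad d=\dim G/H .
\]
The ball $H_T$ has volume $\asymp e^{\delta T}$ for $T\ge1$. We denote by $\mu_{G/H}$ the invariant measure on $G/H$ and by $\dist$ a Riemannian distance on it.

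Gorodnik and Weiss \cite{GW07} showed that a dense orbit $\Gamma y_0\subset G/H$ has a limiting density. Lin and Sarkar \cite{LS24} obtained an error term, conditional on an effective equidistribution statement in $\Gamma\backslash G$. Such statements are now known for many arithmetic quotients \cite{LMW,LMWY25,Lin25}. They imply that $\Gamma_Ty_0$ is locally $e^{-\kappa T}$-dense unless $y_0$ is very close to a discrete orbit. Here $\kappa$ is a small constant produced by a long iteration.

What is the true value of $\kappa$? For a compact set $\Omega\subset G/H$ one has
\begin{equation}\label{pigeon}
\#\{\gamma\in\Gamma_T:\gamma y_0\in\Omega\}\ll e^{\delta T},
\end{equation}
so the pigeonhole principle gives $\kappa\le\delta/d$. Ghosh, Gorodnik and Nevo \cite{GGN18} proved that this bound is attained for \emph{almost every} $y_0$, provided the action of $H$ on $L^2_0(\Gamma\backslash G)$ is tempered. The following is a typical case.

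\begin{theorem}[\cite{GGN18}]\label{GGN}
Let $Q'$ be a nondegenerate indefinite ternary quadratic form. For almost every form $Q$ with the same signature and determinant, every $\eps>0$ and all large $S$, there is $\gamma\in\SL_3(\Z)$ with $\|\gamma\|\le S$ and $\|Q\circ\gamma-Q'\|\le S^{-1/5+\eps}$.
\end{theorem}

The proof uses a mean ergodic theorem and says nothing about a prescribed $Q$. Thus the sharp exponent has been available for typical orbits, and a small exponent for individual ones. We obtain the sharp exponent for individual orbits. The model is the rotation by an irrational number $x$. However Liouville $x$ may be, its first $q$ multiples are $O(1/q)$-dense modulo one for infinitely many $q$.

\subsection{Special theorems: circles and quadratic forms}

If $(G,H)$ is $(\SL_2(\mathbb C),\SL_2(\R))$, or $\SL_2(\R)\times\SL_2(\R)$ with its diagonal, then $G/H$ is the space of oriented circles studied in \cite{LS24}.

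\begin{theorem}\label{circles}
Let $(G,H)$ be one of these two pairs and let $\Gamma$ be arithmetic. Let $\mathsf c$ be any circle whose orbit is not discrete. For almost every circle $\mathsf c'$, the inequality $\dist(\gamma\mathsf c,\mathsf c')<\|\gamma\|^{-\vartheta}$ has infinitely many solutions $\gamma\in\Gamma$ if $\vartheta<2/3$, and finitely many if $\vartheta>2/3$.
\end{theorem}

A real quadratic form is \emph{irrational} if it is not a multiple of a rational form.

\begin{theorem}\label{forms}
Let $Q$ be any irrational form of signature $(n-1,1)$, $n\ge3$, and put $\vartheta_n=\frac{2(n-2)}{(n-1)(n+2)}$. For almost every form $Q'$ with the same signature and determinant, the inequality $\|Q\circ\gamma-Q'\|<\|\gamma\|^{-\vartheta}$ has infinitely many solutions $\gamma\in\SL_n(\Z)$ if $\vartheta<\vartheta_n$, and finitely many if $\vartheta>\vartheta_n$.
\end{theorem}

Note that $\vartheta_3=1/5$, as in Theorem~\ref{GGN}. At some cost in the exponent we can also reach every target value.

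\begin{theorem}\label{oppenheim}
Let $Q$ be a nondegenerate indefinite irrational form in $n\ge3$ variables. For every $\xi\in\R$ and $\eps>0$ there are infinitely many $v\in\Z^n$ with
\[
0<Q(v)-\xi<\|v\|^{-\frac1{16}+\eps}.
\]
\end{theorem}

\begin{remark}
We know of no earlier explicit exponent valid for all irrational ternary forms. A small unspecified exponent follows from \cite{LMWY25}. Almost every ternary form admits the optimal exponent $1$ \cite{GK18,AM18}. For $n\ge5$, explicit bounds for small values are given in \cite{BGHM22}. We do not claim that $1/16$ is sharp.
\end{remark}

\subsection{General theorem: simplified version}

Let $\omega(y_0,y)$ be the supremum of all $\omega$ such that $\dist(\gamma y_0,y)\le e^{-\omega|\gamma|}$ for infinitely many $\gamma\in\Gamma$.

\begin{theorem}\label{simple}
Let $y_0\in G/H$. If $\Gamma$ is arithmetic, assume that $\Gamma y_0$ is not discrete. Otherwise assume that $y_0$ lies outside a certain countable set. For every $\eps>0$ there is $c>0$ such that, for every compact $\Omega\subset G/H$, there are arbitrarily large $T$ with
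\begin{equation}\label{cover}
\mu_{G/H}\bigl\{y\in\Omega:\dist(y,\Gamma_Ty_0)>e^{-(\frac\delta d-\eps)T}\bigr\}\le e^{-cT}.
\end{equation}
Moreover, $\omega(y_0,y)=\delta/d$ for almost every $y$.
\end{theorem}

The full version, Theorem~\ref{full}, identifies the countable set. It also shows that for Diophantine points, such as irrational forms with algebraic coefficients, \eqref{cover} holds for some $T$ in every interval $[T_0,CT_0]$ with $T_0$ large. The proof does not use Ratner's theorems.

\subsection{On the hypotheses}

\begin{remark}
One cannot have \eqref{cover} for all large $T$. Take $\Omega$ a ball in the space of forms of Theorem~\ref{forms}. Consider the forms $Q$ such that, for some $T>j$, the closed $(1/\log T)$-neighborhood of $\Gamma_TQ$ fills less than half of $\Omega$. This set is open, and it is dense because it contains the multiples of rational forms. By Baire's theorem some irrational form belongs to it for every $j$. We do not know whether algebraic forms satisfy \eqref{cover} for all large $T$.
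\end{remark}

\begin{remark}
The rank one hypothesis cannot simply be dropped. Let $Q=Q_1(x_1,\dots,x_6)+\sqrt2\,x_7^2$ have signature $(5,2)$, with $Q_1$ integral. Its $\SL_7(\Z)$-orbit is dense by Ratner's theorem. Modulo integral forms, $Q\circ\gamma$ depends only on the last row of $\gamma$. So the matrices with $\|\gamma\|\le S$ produce only $O(S^7)$ distinct forms in a compact set. The corresponding ball in $\SO(5,2)$ has volume $\gg S^8$.
\end{remark}

\subsection{Outline of the proof}

We follow a random geodesic ray in the $H$-orbit dual to $\Gamma y_0$. At time $tN$ it yields a random point of $\Gamma y_0$. Let $N\varphi(t,r)$ be the Shannon entropy of this point at resolution $e^{-rN}$, in the limit $N\to\infty$. Then $\varphi(t,r)\le\min(dr,\delta t)$, and we seek a time at which equality holds for all $r$.

\begin{enumerate}[label=Part \arabic*.,leftmargin=*]
\item A step along the ray acts linearly on the directions transverse to $H$, and so moves entropy from fine scales to coarse ones. We show that this flow is strictly positive unless the local dimension $\partial_r\varphi$ is $0$ or $d$.
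\item The ray creates entropy at rate $\delta$. If $\partial_t\varphi(t,r)<\delta$, then rays with different pasts merge at resolution $r$. Two different pasts suffice to run the projection inequality of Part~1 \emph{backwards} in time. At all coarser scales the flow is then both nonnegative and nonpositive, so it vanishes. It follows that the profile up to $r$ has the form $\min(dr',\mathrm{const})$. This is the main new step.
\item By Part~2, once all the entropy is visible at some resolution, none is lost at that resolution until $\varphi(t,r)=\min(dr,\delta t)$ occurs. A separate argument shows that the starting condition can be arranged for every orbit in question, including Liouville ones.
\item At such a time the orbit covers a set of subexponentially small measure at the pigeonhole scale. Any spectral gap then spreads this set over almost everything, at a cost $e^{\eps T}$.
\end{enumerate}

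The use of entropy across scales to get a sharp conclusion from a crude separation hypothesis is inspired by Hochman \cite{Hoc14}. The scheme of a projection theorem followed by a spectral gap is that of \cite{LMW,LMWY25,Lin25,BH24,BH25}. Our inequality \eqref{forward} is an entropy form of the multislicing of B\'enard and He \cite{BH24}. Proposition~\ref{linear} is a relative of Bourgain's projection theorem \cite{Bou10,He20} and of the supercritical estimates in \cite{Lin25,BH25}. We prove it directly, as we need it for every irreducible representation.

\subsection{Organization of the paper}

Section~\ref{prelim} collects background. Part~1 occupies Section~\ref{sec:linear}. The function $\varphi$ is constructed in Section~\ref{sec:profile}. Parts 2, 3 and 4 are carried out in Sections~\ref{sec:reverse}, \ref{sec:catch} and \ref{sec:dual}. Section~\ref{sec:final} contains the full theorem and the applications. Implicit constants may depend on $(G,H,\Gamma)$, on $y_0$ and on the compact sets under discussion.

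\section{Preliminaries}\label{prelim}

\subsection{The subgroup $H$}

Let $K_H=K\cap H$, with Haar probability measure $\mathsf m$. Let $\mathbf a$ be the element of a Cartan subspace of $\h$ with $\alpha(\mathbf a)=1$. Put
\[
a_t=\exp(t\mathbf a),\quad A=\{a_t\},\quad M=Z_{K_H}(A),\quad U^\pm=\exp(\h_{\pm\alpha}+\h_{\pm2\alpha}),\quad P^-=MAU^- .
\]
Fix $k_0\in K_H$ with $k_0a_tk_0^{-1}=a_{-t}$.

Let $V\cong\R^d$ be the orthogonal complement of $\h$ in $\g$, with the inner product given by the Cartan involution. We write $hw$ for $\Ad(h)w$. The representation $V$ is irreducible, and it is nontrivial because $\g$ has no center. Let $V=\bigoplus V_\mu$ be its decomposition into eigenspaces of $\mathbf a$, and let $\lambda>0$ be the top eigenvalue. Then $m:=2\lambda$ is an integer, all eigenvalues lie in $\lambda+\Z$, and $\dim V_\mu=\dim V_{-\mu}$. Also $|hw|\le e^{\lambda|h|}|w|$.

For $1\le j\le m$ let $\pi_j$ be the orthogonal projection onto $\bigoplus_{\mu\ge j-\lambda}V_\mu$. Its kernel is $P^-$-invariant. For $\kappa,\kappa'\in K_H$ let $\angle(\kappa,\kappa')$ be the distance in $K_H$ from $\kappa'\kappa^{-1}$ to $M$.

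\begin{lemma}\label{rep}
There are $c,C>0$ such that the following hold.
\begin{enumerate}
\item $d\lambda\ge\delta$.
\item $\mathsf m\{\kappa:|\pi_m\kappa z|\le\tau|z|\}\ll\tau^c$ for all $z\ne0$ and $\tau>0$. There are $\kappa_1,\dots,\kappa_d$ with $\bigcap_i\ker\pi_m\kappa_i=0$.
\item If $\angle(\kappa,\kappa')>0$, then $\ker\pi_j\kappa$ and $\ker\pi_{m+1-j}\kappa'$ are complementary, and
\[
|z|\ll\angle(\kappa,\kappa')^{-C}\bigl(|\pi_j\kappa z|+|\pi_{m+1-j}\kappa'z|\bigr).
\]
The projection $p_j(\kappa,\kappa')$ onto the second kernel along the first equals $h\pi_jh^{-1}$, with $h\in H$ independent of $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $0\ne v\in V_\lambda$. A nonzero $X$ in $\h_{-\alpha}$ or $\h_{-2\alpha}$ lies in a copy of $\mathfrak{sl}_2$ containing $\mathbf a$, for which $v$ is a highest weight vector of positive weight. So $Xv\neq0$. Hence $\dim V_{\lambda-1}\ge m_\alpha$ and $\dim V_{\lambda-2}\ge m_{2\alpha}$. This settles the case $\lambda\ge2$. If $\lambda=1$, then $d=\dim V_0+2\dim V_{-1}\ge\delta$. If $\lambda\in\{\frac12,\frac32\}$, then $m_{2\alpha}=0$, since an $\mathfrak{sl}_2$ for $2\alpha$ would force $\lambda\in\Z$. In that case $d\ge2\dim V_{\lambda-1}\ge2\delta$.

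(2) If $\pi_mK_Hz=0$, then $Hz=P^-K_Hz\subset\ker\pi_m$, so $z=0$ by irreducibility. This gives the second claim. The first is the Remez inequality for the finite-dimensional space of polynomial maps $\kappa\mapsto\pi_m\kappa z$.

(3) Since $H$ is doubly transitive on $H/P^-$, there is $h$ with $hP^-=\kappa^{-1}P^-$ and $hk_0P^-=\kappa'^{-1}P^-$. The two kernels are then $h\ker\pi_j$ and $h\,\mathrm{im}\,\pi_j$. The estimate follows from {\L}ojasiewicz's inequality.
\end{proof}

For almost every pair we may take $h=\exp(X^+)\exp(X^-)$ with $\exp X^\pm\in U^\pm$. We call $x=(X^+,X^-)$ the \emph{parameter} of the pair. Each $p_j$ is a polynomial in $x$. The correspondence is semialgebraic. So under $\mathsf m\otimes\mathsf m$ the parameter has a density of at most polynomial growth, and $|x|^c$ is integrable for some $c>0$.

\subsection{Charts on $G/H$}

The right-invariant Riemannian metric on $G$ descends to $G/H$, and we take $\dist$ to be the resulting distance. The theorems do not depend on this choice. Left translation by $g$ is $e^{O(|g|)}$-Lipschitz. Hence $w\mapsto g\exp(w)H$ is an $e^{O(1+|g|)}$-bi-Lipschitz chart on a fixed ball about $0\in V$. Changes of frame along $H$ are exactly linear:
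\begin{equation}\label{frame}
g\exp(w)H=gh^{-1}\exp(hw)H\qquad(h\in H).
\end{equation}

\subsection{Lattices}

The ball $H_T$ is covered by $O(e^{\delta T})$ left translates of $H_1$, and $\#\Gamma_R\ll e^{O(R)}$. Therefore, uniformly in $g\in G$,
\begin{equation}\label{count}
\#(\Gamma\cap gH_TG_R)\ll e^{\delta T+O(R)}.
\end{equation}
Applied to $\gamma^{-1}$, this gives \eqref{pigeon}. Put $\mathrm{ht}(\Gamma g)=\min_{\gamma\in\Gamma}|\gamma g|$.

\begin{lemma}\label{nondiv}
For fixed $L,\eps>0$, and uniformly for $x$ in a compact subset of $\Gamma\backslash G$,
\[
\mathsf m\bigl\{k:\mathrm{ht}(xka_{-\tau})>\eps N\text{ for some }\tau\in[0,LN]\bigr\}\to0\qquad(N\to\infty).
\]
\end{lemma}

\begin{proof}
There is a one-parameter unipotent subgroup of $H$ with $u_s\in K_Ha_{-\tau}K_H$ for $s=2\sinh(\tau/2)$. By Dani and Margulis \cite[Theorem 6.1]{DM93}, for each $\eta>0$ there is $R$ with the following property: for all our $x$, all $k\in K_H$ and all $S>0$, the proportion of $s\in[0,S]$ with $\mathrm{ht}(xku_s)>R$ is at most $\eta$. Integrate over $k$ with $S=2\sinh\frac{\tau+1}2$. As $\mathrm{ht}$ is right $K_H$-invariant and $1$-Lipschitz along the flow, we get $\mathsf m\{k:\mathrm{ht}(xka_{-\tau})>R+1\}\ll\eta$ for all $\tau\ge0$. An excursion to height $\eps N$ stays above $R+1$ for a time at least $\eps N-R-1$. By Markov's inequality its probability is $O_{L,\eps}(\eta)$ for large $N$.
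\end{proof}

\begin{lemma}\label{gap}
There is $c_0>0$ such that for all measurable $S\subset\Gamma\backslash G$ and integers $q\geq1$, the invariant probability measure $\hat\mu$ satisfies $\hat\mu(S)\,(1-\hat\mu(SH_q))\le e^{-c_0q}$.
\end{lemma}

\begin{proof}
The representation of $G$ on $L^2_0(\Gamma\backslash G)$ has no almost invariant vectors \cite{BC10}. By \cite[Theorem C]{Sha00}, a probability measure on $G$ then acts with spectral radius less than one, provided that its projection to no simple factor is supported on an amenable subgroup. The algebra $\h$ lies in no proper ideal of $\g$, since it would otherwise act trivially on a nonzero subspace of $V$. So the theorem applies to the uniform measure $\sigma$ on $H_1$, and the self-adjoint operator defined by $\sigma$ has norm less than one. Now pair $1_S*\sigma^{*q}$ with the indicator function of the complement of $SH_q$.
\end{proof}

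\subsection{Entropy}

We work with sequences of random variables attached to a sequence $N\to\infty$, and suppress the index. Limits, and the symbol $o(\cdot)$ in the variable $N$, refer to a fixed nonprincipal ultrafilter. We denote by $\HH(X\mid\CC)$ and $\II(X;X'\mid\CC)$ the limits of Shannon entropy and mutual information divided by $N$. The conditioning need not be discrete. For $z\in V$, let $[z]_r$ be the cube containing $z$ in the grid of side $e^{-rN}$.

We say that $X$ \emph{determines} $X'$ if, for each value of $X$, the variable $X'$ takes at most $e^{o(N)}$ values, with a uniform bound. Then $\HH(X'\mid X)=0$. Two variables are \emph{equivalent} if each determines the other.

Let $\Div$ denote Kullback--Leibler divergence. We use two standard consequences of $\Div(\PP\|\QQ)=o(N)$.
\begin{enumerate}[label=(D\arabic*)]
\item An event of $\QQ$-probability at most $e^{-cN}$, with $c>0$ fixed, has $\PP$-probability $o(1)$.
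\item If $f\ge0$ and $\EE_\QQ e^{cf}=O(1)$ for a fixed $c>0$, then $\EE_\PP f=o(N)$.
\end{enumerate}
A random $\kappa\in K_H$ is \emph{nearly uniform over} $X$ if $\Div(\law(X,\kappa)\,\|\,\law(X)\otimes\mathsf m)=o(N)$. In that case let $\kappa_1,\dots,\kappa_q$ be copies of $\kappa$ that are conditionally independent given $X$. By the chain rule, the tuple is nearly uniform over $X$ in $K_H^q$. With (D2) this gives
\begin{equation}\label{generic}
\II(X;\kappa_1,\dots,\kappa_q)=0,\qquad \EE\log^+\frac1{|f(\kappa_1,\dots,\kappa_q)|}=o(N)
\end{equation}
for each fixed polynomial $f$ that does not vanish identically on $K_H^q$. Likewise $\EE\log^+(1/\angle(\kappa_i,\kappa_{i'}))=o(N)$ for $i\ne i'$.

\section{Rigidity for linear projections}\label{sec:linear}

In this section a random vector $X$ inside $\HH$ or $\II$ stands for $[X]_1$, and $\eta=e^{-N}$.

\begin{proposition}\label{linear}
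Let $C$ be a discrete random variable, $Y$ a random point of $\eta\Z^d\cap[0,1]^d$, $\kappa$ a random element of $K_H$, and $\rho>0$. Suppose that:
\begin{enumerate}
\item $\kappa$ is nearly uniform over $(C,Y)$;
\item $\HH(Y\mid C)=\rho$, and for each $\eps\in\{1,\frac12,\frac13,\dots\}$, with probability $1-o(1)$ the cube $[Y]_\eps$ has conditional probability at most $\eta^{\rho\eps/2}$ given $C$;
\item $\sum_{j=1}^m\HH(\pi_j\kappa Y\mid C,\kappa)\le\lambda\rho$.
\end{enumerate}
Then $\rho=d$.
\end{proposition}

We first construct a family of operators with nondegenerate matrix coefficients. Take $2dm$ pairs of directions, with joint parameter $x$. For $1\le i\le d$ and $1\le j\le m$, let $p_{ij}$ and $p'_{ij}$ be the projections $p_j$ of two of these pairs, using each pair once. Put
\begin{equation}\label{Tdef}
T(x)=\prod_{i=1}^d\prod_{j=1}^m\bigl(1-p_{ij}+p_{ij}p'_{ij}\bigr).
\end{equation}

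\begin{lemma}\label{osc}
There is $c>0$ such that for all $R\ge1$ and $\theta,z\in V$, the average of $e^{\mathrm i\langle\theta,T(x)z\rangle}$ over the cube $\|x\|_\infty\le R$ is $O((|\theta||z|)^{-c})$.
\end{lemma}

\begin{proof}
We claim that the polynomial $x\mapsto\langle\theta,T(x)z\rangle$ is nonconstant when $\theta,z\ne0$. Suppose it is constant. As $U^+U^-MA$ is dense in $H$, it keeps the same value when the $p_{ij},p'_{ij}$ are arbitrary $H$-conjugates of $\pi_j$. Take $X\in\h_\alpha$ and $h_i\in H$, and set
\[
p_{ij}=h_i\pi_jh_i^{-1},\qquad p'_{ij}=h_ie^{\tau_iX}\pi_je^{-\tau_iX}h_i^{-1}.
\]
The $i$th inner product in \eqref{Tdef} equals $1$ at $\tau_i=0$. Its derivative there is
\[
-h_i\sum_j\pi_jX(1-\pi_j)\,h_i^{-1}=-h_iXh_i^{-1},
\]
because $X$ raises weights by exactly one. The conjugates of $X$ span $\h$. Differentiating in $\tau_1,\dots,\tau_l$ therefore gives $\langle\theta,X_1\cdots X_lz\rangle=0$ for all $X_i\in\h$ and $1\le l\le d$. These vectors span $V$ by irreducibility, a contradiction.

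By compactness, some nonconstant coefficient of the polynomial has size $\gg|\theta||z|$. Rescaling the cube does not decrease it. The van der Corput estimate \cite[\S7]{CCW99} states that $|\int_{[0,1]^q}e^{\mathrm if}|\ll_{q,D}\Lambda^{-1/D}$ if $f$ has degree at most $D$ and a nonconstant coefficient of size $\Lambda$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{linear}]
Fix a small $\eps$ as in (2) and a large integer $n$, to be chosen in Step~4. Let $\kappa_1,\dots,\kappa_q$, with $q=3+4dmn$, be conditionally independent copies of $\kappa$ given $(C,Y)$. Put $\CC=(C,\kappa_1,\dots,\kappa_q)$.

Call a $\CC$-measurable linear map $L$ \emph{tame} if $\EE\log(2+\|L\|)=o(N)$. Then $\HH(LX\mid X,\CC)=0$. By Lemma~\ref{rep}(3) and \eqref{generic}, all linear maps used below are tame, as are the inverses of those said to be injective. Rounding to the grid therefore affects none of the identities.

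Let $e_j=\HH(\pi_j\kappa Y\mid C,\kappa)$. By \eqref{generic}, $\HH(Y\mid\CC)=\rho$ and $\HH(\pi_j\kappa_iY\mid\CC)=e_j$ for all $i$. Lemma~\ref{rep}(3) gives $e_j+e_{m+1-j}\ge\rho$, and (3) forces equality for every $j$. So for every $p=p_j(\kappa_i,\kappa_{i'})$ with $i\ne i'$,
\begin{equation}\label{split}
\HH(pY\mid\CC)=e_j,\qquad\HH((1-p)Y\mid\CC)=e_{m+1-j}=\rho-e_j .
\end{equation}

\medskip\noindent\emph{Step 1. Small doubling in one coordinate.}
Using the pair $(\kappa_1,\kappa_2)$, put
\[
Y_{\rm top}=p_mY,\qquad Y_{\rm mid}=(p_1-p_m)Y,\qquad Y_{\rm bot}=(1-p_1)Y.
\]
The map $\pi_m\kappa_3$ is injective on $\mathrm{im}\,p_m=\ker\pi_1\kappa_2$ and on $\ker p_1=\ker\pi_1\kappa_1$. Let $X_1=\pi_m\kappa_3Y_{\rm top}$ and $X_2=\pi_m\kappa_3Y_{\rm bot}$.

Until the end of this paragraph, condition all entropies on $(\CC,Y_{\rm mid})$. By \eqref{split}, $\HH(X_1),\HH(X_2)\le e_m$ and $\HH(X_1\mid X_2)=\HH(X_2\mid X_1)=\rho-e_1=e_m$. So $\HH(X_1,X_2)=2e_m$. Also $\HH(X_1+X_2)\le\HH(\pi_m\kappa_3Y)\le e_m$. With $W=([Y_{\rm mid}]_1,[X_1+X_2]_1)$ we get $\HH(X_1\mid W)\ge e_m$. Let $(X_1',X_2')$ be a conditionally independent copy of $(X_1,X_2)$ given $(\CC,W)$. Then $X_1-X_2'=X_1'-X_2$ up to $O(\eta)$, so submodularity gives
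\[
\HH(X_1-X_2')\le\HH(X_1,X_2')+\HH(X_1',X_2)-\HH(X_1,X_2,X_1',X_2')\le2e_m+2e_m-3e_m=e_m .
\]
This is the entropic Balog--Szemer\'edi--Gowers argument of \cite{Tao10}, in the form given in \cite{GGMT25}.

Given $W$, the vectors $X_1-X_2'$ and $X_1+X_1'$ differ by a constant, up to $O(\eta)$. Since $\HH(Y_{\rm top}\mid\CC)=e_m$, we have shown that
\begin{equation}\label{bsg}
\II(Y_{\rm top};W\mid\CC)=0,\qquad\HH(Y_{\rm top}+Y_{\rm top}'\mid\CC,W)\le e_m ,
\end{equation}
where $Y'_{\rm top}$ is a conditionally independent copy of $Y_{\rm top}$.

Now sample $W'$, given $(\CC,Y)$, from the conditional law of $W$ given $(\CC,[Y_{\rm top}]_1)$. Put $\CC'=(\CC,W')$. Then \eqref{bsg} holds with $W'$ in place of $W$, and $\II(Y;W'\mid\CC)=\II(Y_{\rm top};W\mid\CC)=0$. Hence $\II(Y;\CC'\mid C)=0$, and \eqref{split} holds with $\CC'$ in place of $\CC$.

\medskip\noindent\emph{Step 2. Periods.}
In this step all entropies are conditioned on $\CC'$. A random vector $Z$ is a \emph{period} if it is conditionally independent of $Y$ and $\HH(Y+Z)\le\rho$. Equivalently, $\II(Z;Y+Z)=0$. Let $Y,Y_1,\dots,Y_n$ be conditionally independent and identically distributed given $\CC'$. Put $Z_l=p_m(\kappa_1,\kappa_2)Y_l$. By \eqref{bsg} and \eqref{split}, $\HH(Y+Z_l)\le e_m+e_1=\rho$. So each $Z_l$ is a period.

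Let $Z$ be a period and $L$ a tame map. By data processing,
\[
\HH(LY+LZ)-\HH(LY)=\II(Z;LY+LZ)\le\II(Z;Y+Z)=0.
\]
Let $Z,Z'$ be periods that are jointly independent of $Y$, and let $p$ be as in \eqref{split}. Then
\[
\HH\bigl(Y+(1-p)Z+pZ'\bigr)\le\HH((1-p)(Y+Z))+\HH(p(Y+Z'))=\rho ,
\]
so $(1-p)Z+pZ'$ is a period. Taking $Z=0$ shows that these projections preserve periods. Taking $Z'=p'Z$ then shows that $1-p+pp'$ preserves them.

Divide $\kappa_4,\dots,\kappa_q$ into $n$ groups, with parameters $x_1,\dots,x_n$. Each $T(x_l)Z_l$ is a period. For independent variables one has $\HH(Y+Z+Z')-\HH(Y+Z')\le\HH(Y+Z)-\HH(Y)$ \cite{KV83}. So $\Sigma=\sum_lT(x_l)Z_l$ is a period too, and
\begin{equation}\label{sigma}
\HH(\Sigma\mid\CC')\le\HH(Y+\Sigma\mid\CC')\le\rho .
\end{equation}

\medskip\noindent\emph{Step 3. An independent model.}
Let $\PP$ be the law of $(\CC',Y_1,\dots,Y_n)$. Define a second law $\QQ$ as follows. The variable $C$ keeps its law. The $\kappa_i$ are Haar distributed and independent of $C$ and of each other. The variable $W'$ keeps its conditional law given $\CC$. Given $\CC'$, the $Y_l$ are independent with distribution $\law(Y\mid C)$. By the chain rule, (1) and $\II(Y;\CC'\mid C)=0$ give $\Div(\PP\|\QQ)=o(N)$.

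Call a value of $Y$ \emph{good} if it satisfies the bound in (2). Let $\nu_C$ be the restriction of $\law(Y\mid C)$ to good values. It gives mass $O(\eta^{\rho\eps/2})$ to any ball of radius $\eta^\eps$. Combine this with Lemma~\ref{rep}(2) and Markov's inequality. We obtain $c>0$, independent of $\eps$ and $n$, such that
\begin{equation}\label{frost}
\nu_C\otimes\nu_C\{(z,z'):|\pi_m\kappa_1(z-z')|\le\eta^{2\eps}\}\le\eta^{c\eps}
\end{equation}
outside an event of $\QQ$-probability $O(\eta^{c\eps})$. We take $c$ no larger than the constant of Lemma~\ref{osc}.

Let $\mathcal G$ be the event that \eqref{frost} holds, that all $Y_l$ are good, and that all $\|x_l\|_\infty\le R$. By (2), (D1) and (D2), we can choose $R=e^{o(N)}$ with $\PP(\mathcal G)=1-o(1)$.

\medskip\noindent\emph{Step 4. The sum has almost full entropy.}
For a cube $\sigma$ of side $\eta$, let $f(\sigma)=\QQ(\mathcal G,\ \Sigma\in\sigma\mid\CC')$. Write $p_m=p_m(\kappa_1,\kappa_2)$. On the event that \eqref{frost} holds and all $\|x_l\|_\infty\le R$, the usual Fourier bound for collision probabilities gives
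\[
\sum_\sigma f(\sigma)^2\ll\eta^d\int_{|\theta|\le1/\eta}\prod_{l=1}^n\bigl|\widehat{\nu_C}\bigl((T(x_l)p_m)^{\mathrm t}\theta\bigr)\bigr|^2\,d\theta .
\]
Outside that event $f=0$.

Under $\QQ$ the $x_l$ are independent. On the cube of radius $R$, the law of each is at most $e^{o(N)}$ times the uniform probability measure. The uniform average of the $l$th factor is the average over $x$ of
\[
\iint e^{\mathrm i\langle\theta,T(x)p_m(z-z')\rangle}\,d\nu_C(z)\,d\nu_C(z').
\]
We have $|p_mz|\ge|\pi_m\kappa_1z|$. So by \eqref{frost} and Lemma~\ref{osc}, this average is $O(\eta^{c\eps})$ when $|\theta|\ge\eta^{-3\eps}$. Choose $n>d/(c\eps)$. Then
\[
\EE_\QQ\sum_\sigma f(\sigma)^2\ll\eta^{d-3d\eps}+\eta^{c\eps n-o(1)}\ll\eta^{d-3d\eps}.
\]

Let $\mathcal S$ be the set of cubes $\sigma$ with $\PP(\Sigma\in\sigma\mid\CC')\ge\eta^{d-4d\eps}$. It has at most $\eta^{-d+4d\eps}$ elements. By Cauchy--Schwarz, $\QQ(\mathcal G,\ [\Sigma]_1\in\mathcal S)\ll\eta^{d\eps/2}$. By (D1), $\PP([\Sigma]_1\in\mathcal S)=o(1)$. Thus $\HH(\Sigma\mid\CC')\ge d-4d\eps$. By \eqref{sigma}, and since $\eps$ is arbitrarily small, $\rho=d$.
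\end{proof}

\section{The entropy profile of an orbit}\label{sec:profile}

Fix sequences $N\to\infty$, $b\in G$ and $\mathcal E\subset K_H$. We assume that $b$ stays in a compact set and that $\mathsf m(\mathcal E)$ is bounded below. For $k\in K_H$ and $t\ge0$, choose $\gamma_t\in\Gamma$ measurably so as to minimize $|g_t|$, where
\[
g_t=\gamma_tbka_{-tN}.
\]
Put
\[
y_t=g_tH=\gamma_tbH,\qquad\beta_{t,s}=\gamma_t\gamma_{t-s}^{-1}\quad(0\le s\le t).
\]
For $r\ge0$ fix a Voronoi partition of $G/H$ associated with a maximal $e^{-rN}$-separated set. Let $[y]_r$ be the cell containing $y$.

An element $g\in G$ depending on $k$ is \emph{small} if $|g|=o(N)$ uniformly in $k$. A small element of $\Gamma$ takes $e^{o(N)}$ values, and a small element of $G$ distorts distances by $e^{o(N)}$.

A variable $X$ is \emph{flat} if it takes at most $e^{\HH(X)N+o(N)}$ values, each with probability at most $e^{-\HH(X)N+o(N)}$. Flatness passes to equivalent variables. If $X$ and $(X,X')$ are flat, then
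\begin{equation}\label{flat}
\PP(X'\mid X)=e^{-\HH(X'\mid X)N+o(N)}\quad\text{with probability }1-o(1).
\end{equation}

\begin{proposition}\label{regular}
We can shrink $\mathcal E$ to a set of measure $e^{-o(N)}$ so that, for $k$ uniformly distributed on it, the following hold.
\begin{enumerate}
\item $g_t$ is small, uniformly for $t$ in any bounded interval.
\item $([y_t]_r,\beta_{t,s})$ is flat for all $r\ge0$ and $0\le s\le t$.
\end{enumerate}
This can be done for two choices of $b$ at once.
\end{proposition}

\begin{proof}
By Lemma~\ref{nondiv} there is $L\to\infty$, with $L\le\log N$, such that $\sup_{t\le L}|g_t|=o(N)$ after a set of measure $o(1)$ is discarded. Consider the $O(L^6)$ variables $X$ in (2) with $r,s,t\in L^{-1}\Z\cap[0,L]$. Each takes $e^{O(LN)}$ values. Discard those $k$ for which some $X(k)$ has measure less than $e^{-L^2N}$. This again removes measure $o(1)$.

Sort the remaining $k$ by the integer parts of the numbers $-\log\mathsf m\{X=X(k)\}$. There are at most $(L^2N+1)^{O(L^6)}=e^{o(N)}$ classes, and we keep the largest. On it every such $X$ is flat, uniformly. If $t-t'=o(1)$, then $\gamma_t\gamma_{t'}^{-1}$ is small. So every variable in (2) is equivalent to one with parameters on the grid.
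\end{proof}

From now on $k$ is uniformly distributed on this set. The \emph{profile} is
\[
\varphi(t,r)=\HH([y_t]_r).
\]
It is nondecreasing and $d$-Lipschitz in $r$, and $\varphi(t,0)=0$. It is Lipschitz in $t$ because $|\beta_{t,s}|\le sN+o(N)$. By \eqref{count}, $\gamma_t$ takes at most $e^{\delta tN+o(N)}$ values. Thus
\[
0\le\varphi(t,r)\le\min(dr,\delta t).
\]

We now introduce coordinates in which a step of the ray is linear. Fix $r_*>0$ and a time $t$, and let $c=[y_t]_{r_*}$. For each value of $c$ fix a small $g_c$ with $g_cH\in c$. We can write
\begin{equation}\label{coord}
g_t=g_c\exp(w)\,\kappa^{-1}p,\qquad w\in V,\quad|w|\le e^{-r_*N+o(N)},\quad\kappa\in K_H,\quad p\in AU^-\text{ small}.
\end{equation}
Here $c$ and $w$ are functions of $\gamma_t$. We call $(c,w,\kappa)$ the \emph{forward coordinates} at time $t$. For $r\ge r_*$, the variables $[y_t]_r$ and $(c,[w]_r)$ are equivalent.

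\begin{lemma}\label{step}
The forward coordinates have the following properties.
\begin{enumerate}
\item $\HH(\gamma_t)=\delta t$, and $\kappa$ is nearly uniform over $\gamma_t$.
\item Let $0<s<r_*/\lambda$ and $\beta=\beta_{t+s,s}$. Then $g'=\beta g_c\kappa^{-1}a_{-sN}$ is small, and
\begin{equation}\label{linstep}
y_{t+s}=g'\exp(a_{sN}\kappa w)H .
\end{equation}
In particular, $(c,\kappa)$ determines $\beta$, and $\HH(\beta\mid c)\le\delta s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix a value $\gamma$ of $\gamma_t$ and put $h_\gamma=\exp(-w)g_c^{-1}\gamma b\in H$. By \eqref{coord}, $h_\gamma k\in\kappa^{-1}a_{tN+o(N)}U^-$. So $\kappa^{-1}$ is the image of $k$ under the action of $h_\gamma$ on $K_H=H/AU^-$. The Jacobian of this action at $k$ is $e^{\delta tN+o(N)}$. Hence $(\gamma_t,\kappa)$ has density at most $e^{-\delta tN+o(N)}$ with respect to the product of counting measure and $\mathsf m$. As $\gamma_t$ takes at most $e^{\delta tN+o(N)}$ values, both claims follow.

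(2) We have $g_{t+s}=\beta g_ta_{-sN}=g'\exp(a_{sN}\kappa w)\,(a_{sN}pa_{-sN})$. The last two factors are small, and the last lies in $H$. This gives the first two claims. The remaining ones follow from the smallness of $g'$ and \eqref{count}.
\end{proof}

By \eqref{frame}, formula \eqref{linstep} remains true if $\kappa$ is replaced, both there and in $g'$, by any direction for which $g'$ is small. In particular we may replace $\kappa$ by a function of $(c,\beta)$, by choosing one $k$ for each value of this pair.

Time can be reversed, because $g_{t-s}k_0=\beta_{t,s}^{-1}(g_tk_0)a_{-sN}$. Applying \eqref{coord} to $g_tk_0$ defines the \emph{backward coordinates} at time $t$. They satisfy Lemma~\ref{step}(2) with $\beta_{t,s}^{-1}$ and $y_{t-s}$ in place of $\beta$ and $y_{t+s}$. The backward direction need not be nearly uniform.

\section{Time reversal}\label{sec:reverse}

Call $t>0$ \emph{regular} if $\varphi$ is differentiable at $(t,r)$, as a function of two variables, for almost every $r$. By Rademacher's theorem almost every $t$ is regular.

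\begin{theorem}\label{key}
Let $t$ be regular. Suppose that $\varphi$ is differentiable at $(t,r_0)$, where $r_0>0$, and that $\partial_t\varphi(t,r_0)<\delta$. Then
\[
\varphi(t,r)=\min\bigl(dr,\varphi(t,r_0)\bigr)\qquad\text{for }0\le r\le r_0.
\]
\end{theorem}

\subsection{Estimates for one step}

Fix a small $r_*>0$ and let $0<s<\min(t,r_*/\lambda)$. Write $y^-=y_{t-s}$, $y^+=y_t$ and $\beta=\beta_{t,s}$. Let $(c,w,\kappa)$ be the forward coordinates at time $t-s$. Let $(\hat c,\hat w,\hat\kappa)$ be the backward coordinates at time $t$, with $\hat\kappa$ replaced by a function of $(\hat c,\beta)$ as above. For $r\ge r_*$ define
\begin{align*}
J^\pm(r)&=\HH([y^\pm]_r,\beta),& B_s(r)&=\HH(\beta\mid[y^+]_r),\\
e_j(r)&=\HH([\pi_j\kappa w]_{r+s}\mid c,[w]_r,\kappa),&\hat e_j(r)&=\HH([\pi_j\hat\kappa\hat w]_{r+s}\mid\hat c,[\hat w]_r,\beta),
\end{align*}
and
\[
D_s(r)=\sum_{j=1}^me_j(r)-\lambda\bigl(\varphi(t-s,r+s)-\varphi(t-s,r)\bigr).
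\]
The functions $J^\pm$ are $d$-Lipschitz, $B_s$ is nonincreasing, and $e_j,\hat e_j$ take values in $[0,ds]$. The quantity $B_s$ measures the uncertainty about the past.

\begin{lemma}\label{onestep}
For $r\ge r_*$ and $u>0$ we have $D_s(r)\ge0$ and
\begin{gather}
J^-(r)=\varphi(t-s,r)+\delta s,\qquad J^+(r)=\varphi(t,r)+B_s(r),\qquad0\le B_s(r)\le\delta s,\label{J}\\
\varphi(t,r+u)-\varphi(t,r)\ge\tfrac1d\bigl(\varphi(t-s,r+\lambda s+u)-\varphi(t-s,r+\lambda s)\bigr).\label{transport}
\end{gather}
For $r\ge2r_*$, with $r^{(j)}=r+(j-\lambda)s$, we have
\begin{gather}
\sum_{j=1}^me_j(r^{(j-1)})\le J^+(r)-J^-(r-\lambda s)\le d\lambda s,\label{forward}\\
\sum_{j=1}^m\hat e_j(r^{(j-1)})\le J^-(r)-J^+(r-\lambda s).\label{backward}
\end{gather}
\end{lemma}

\begin{proof}
By Lemma~\ref{step},
\[
\delta s=\HH(\gamma_t)-\HH(\gamma_{t-s})\le\HH(\beta\mid\gamma_{t-s})\le\HH(\beta\mid[y^-]_r)\le\delta s,
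\]
and likewise $B_s(r)\le\delta s$. This is \eqref{J}.

Let $\kappa_1,\kappa_2,\dots$ be conditionally independent copies of $\kappa$ given $\gamma_{t-s}$. By \eqref{generic}, conditioning on finitely many of them does not change the entropies of functions of $\gamma_{t-s}$. Lemma~\ref{rep}(3), applied to $\kappa_1$ and $\kappa_2$, gives
\[
e_j(r)+e_{m+1-j}(r)\ge\varphi(t-s,r+s)-\varphi(t-s,r).
\]
Summing over $j$ gives $D_s(r)\ge0$.

By \eqref{linstep}, $(c,[w]_{r+\lambda s},\kappa)$ determines $[y^+]_r$, and $(c,\kappa,[y^+]_{r+u})$ determines $[\pi_m\kappa w]_{r+\lambda s+u}$. So the left side of \eqref{transport} is at least
\[
\HH([\pi_m\kappa w]_{r+\lambda s+u}\mid c,[w]_{r+\lambda s},\kappa).
\]
By Lemma~\ref{rep}(2), the polynomial $\det\sum_{i\le d}\kappa_i^{-1}\pi_m\kappa_i$ is not identically zero. By \eqref{generic}, the $d$ projections $\pi_m\kappa_iw$ therefore recover $w$ at the same resolution with no loss of normalized entropy. Subadditivity gives \eqref{transport}.

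By the backward form of \eqref{linstep}, $(\beta,[y^+]_r)$ determines $[y^-]_{r-\lambda s}$. Hence
\[
J^+(r)-J^-(r-\lambda s)=\HH([y^+]_r\mid\beta,[y^-]_{r-\lambda s}).
\]
For the upper bound in \eqref{forward}, use \eqref{linstep} with a direction depending only on $(c,\beta)$. The image under $a_{sN}$ of a ball of radius $e^{-(r-\lambda s)N}$ meets $O(e^{d\lambda sN})$ cubes of side $e^{-rN}$, since $\det(a_{sN}|_V)=1$.

For the lower bound, condition also on $\kappa$. The entropy is then at least $\HH([a_{sN}\kappa w]_r\mid c,[w]_{r^{(0)}},\kappa)$. Given $\kappa$, the cube $[a_{sN}\kappa w]_r$ determines each $X_j=[\pi_j\kappa w]_{r^{(j)}}$. Moreover $[w]_{r^{(j-1)}}$ determines $X_1,\dots,X_{j-1}$. The chain rule now gives \eqref{forward}. The same argument in backward coordinates gives \eqref{backward}.
\end{proof}

We integrate these inequalities over an interval $I=[r',r'']\subset[2r_*,\infty)$. Write $\Delta f=f(r'')-f(r')$. If $f$ is $d$-Lipschitz and $u=O(s)$, then $\int_I(f(r+u)-f(r))\,dr=u\,\Delta f+O(s^2)$. A shift by $O(s)$ changes the integrals of $e_j$ and $\hat e_j$ by $O(s^2)$. Also $\Delta J^-=\Delta\varphi(t-s,\cdot)$. So \eqref{forward} and \eqref{backward} yield
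\begin{align}
\int_I(J^+-J^-)&\ge\int_ID_s-O(s^2),\label{intf}\\
\int_I(J^--J^+)&\ge\int_I\sum_j\hat e_j-\lambda s\,\Delta J^+-O(s^2),\label{intb}
\end{align}
with constants independent of $I$.

\subsection{Proof of Theorem~\ref{key}}

Put $\zeta=\delta-\partial_t\varphi(t,r_0)>0$. Below, $o(s)$ refers to $s\to0$, after the limit in $N$ has been taken.

\medskip\noindent\emph{Step 1. The past is uncertain.}
Fix $L>0$ and take $I=[r_0-Ls,r_0]$. By \eqref{J} and differentiability, on $I$ we have
\[
J^+-J^-\le B_s(r_0-Ls)-\zeta s+o(s).
\]
By \eqref{intf} and $D_s\ge0$, we get $B_s(r_0-Ls)\ge(\zeta-O(1/L))s+o(s)$. Since $B_s$ is nonincreasing and $L$ is arbitrary,
\begin{equation}\label{past}
\liminf_{s\to0}B_s(r_1)/s\ge\zeta\qquad\text{for every }r_1\in(0,r_0).
\end{equation}

\medskip\noindent\emph{Step 2. The forward inequality is almost an equality.}
Fix $r_1<r_0$ and a closed interval $I\subset[2r_*,r_1)$, and let $s$ be small. Let $k'$ be a conditionally independent copy of $k$ given $X=(\hat c,[\hat w]_{r_1})$. Primes denote objects attached to $k'$. At levels up to $r_1$ we need not distinguish $\hat w$ from $\hat w'$.

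We claim that for all sufficiently small $\sigma\in(0,s)$,
\begin{equation}\label{apart}
\PP\bigl(\angle(\hat\kappa,\hat\kappa')\le e^{-2\sigma N}\bigr)=o(1).
\end{equation}
The geodesic $\tau\mapsto\hat\kappa^{-1}a_{-\tau}o$ starts at $o$, as does the geodesic defined by the original backward direction. At time $sN$ they are within distance $o(N)$ of each other. By convexity the same holds at time $\sigma N$. Thus $\beta_{t,\sigma}^{-1}g_{\hat c}\hat\kappa^{-1}a_{-\sigma N}$ is small, and so is its primed version. On the event in \eqref{apart}, $|a_{\sigma N}\hat\kappa'\hat\kappa^{-1}a_{-\sigma N}|=O(1)$. Therefore $\beta_{t,\sigma}^{-1}\beta'_{t,\sigma}$ is small, and $\beta'_{t,\sigma}$ lies in a set of $e^{o(N)}$ elements depending only on $k$. But $B_\sigma(r_1)>0$ by \eqref{past}. So by \eqref{flat}, with probability $1-o(1)$, the value of $\beta'_{t,\sigma}$ has exponentially small conditional probability given $X$. This proves the claim.

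Put $\tilde J(r)=\HH([y^+]_r,\beta,\beta')$, so that $0\le\tilde J-J^+\le\delta s$. For $r\in I$, the value of $\hat e_j(r)$ is unchanged if $(\hat\kappa,\beta)$ is replaced by $(\hat\kappa',\beta')$. Condition on both $\beta$ and $\beta'$, apply Lemma~\ref{rep}(3) and \eqref{apart}, and let $\sigma\to0$. We get
\[
\hat e_j(r)+\hat e_{m+1-j}(r)\ge\tilde J(r+s)-\tilde J(r).
\]
Summing over $j$ and integrating,
\[
\int_I\sum_j\hat e_j\ge\lambda s\,\Delta\tilde J-O(s^2)\ge\lambda s\,\Delta J^+-O(s^2).
\]
Now add \eqref{intf} and \eqref{intb}. The result is
\begin{equation}\label{defect}
\int_ID_s=O(s^2).
\end{equation}

\medskip\noindent\emph{Step 3. The local dimension is $0$ or $d$.}
By \eqref{defect} and $D_s\ge0$, there is a sequence $s_i\to0$ with $D_{s_i}(r)/s_i\to0$ for almost every $r\in I$. Fix such an $r$ at which $\varphi$ is differentiable, and suppose that $\rho=\partial_r\varphi(t,r)>0$. For $s=s_i$ and each fixed $\eps\in(0,1]$,
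\[
\varphi(t-s,r+\eps s)-\varphi(t-s,r)=\rho\eps s+o(s),\qquad\sum_je_j(r)=\lambda\rho s+o(s).
\]

Let $C=(c,[w]_r)$. Let $Y$ be the position of $w$ in its cube $[w]_r$, rescaled to the unit cube and rounded to precision $e^{-s_iN}$. For each $i$ choose a term $N_i$ of our sequence such that $s_iN_i\ge i$ and the following hold. The errors $o(N)$ in Lemma~\ref{step}(1), in the entropies just displayed, and in \eqref{flat} for $\eps=1,\frac12,\dots,\frac1i$ are at most $s_iN_i/i$. The exceptional probabilities are at most $1/i$.

With $s_iN_i$ as the new scale parameter, $(C,Y,\kappa)$ satisfies the hypotheses of Proposition~\ref{linear}. Hence $\rho=d$. As $r_*$, $r_1$ and $I$ were arbitrary,
\begin{equation}\label{zerod}
\partial_r\varphi(t,r)\in\{0,d\}\qquad\text{for almost every }r\in(0,r_0).
\end{equation}

\medskip\noindent\emph{Step 4. The slope cannot increase.}
Suppose that $0<r'<r''<r_0$ are points of differentiability with $\partial_r\varphi(t,r')=0$ and $\partial_r\varphi(t,r'')=d$. Take $r_*<r'/2$, and put $\Theta=\varphi(t-s,r''-\lambda s)-\varphi(t-s,r'-\lambda s)$.

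By \eqref{transport}, $\partial_r\varphi(t,r)>0$ at almost every $r$ where $\partial_r\varphi(t-s,r+\lambda s)>0$. With \eqref{zerod}, this gives $\partial_r\varphi(t,r)\ge\partial_r\varphi(t-s,r+\lambda s)$ almost everywhere on $[r',r'']$. Integrating, and using differentiability at the two endpoints,
\[
\varphi(t,r'')-\varphi(t,r')\ge\varphi(t-s,r''+\lambda s)-\varphi(t-s,r'+\lambda s)=\Theta+2d\lambda s+o(s).
\]
On the other hand, \eqref{forward} gives $J^+(r'')-J^+(r')\le\Theta+d\lambda s$. By \eqref{J} and \eqref{past},
\[
\varphi(t,r'')-\varphi(t,r')\le\Theta+d\lambda s+B_s(r')-B_s(r'')\le\Theta+d\lambda s+(\delta-\zeta)s+o(s).
\]
So $d\lambda\le\delta-\zeta$, which contradicts Lemma~\ref{rep}(1). Hence the slope of $\varphi(t,\cdot)$ on $(0,r_0)$ is $d$ on an initial interval and $0$ afterwards. \qed

\section{Reaching the pigeonhole scale}\label{sec:catch}

\begin{definition}
Let $y_0=g_0H$.
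\begin{enumerate}
\item The point $y_0$ is \emph{thin} if the limit set of the discrete group $\Lambda=H\cap g_0^{-1}\Gamma g_0$ is not the whole boundary of $H/K_H$.
\item The point $y_0$ is \emph{separated} if there is $C$ such that $\dist(\gamma y_0,y_0)\ge e^{-C(1+|\gamma|)}$ whenever $\gamma\in\Gamma$ and $\gamma y_0\ne y_0$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{good}
Let $y_0$ be thin. There are sequences $N$ and $b$, with $bH\in\Gamma_{o(N)}y_0$, an associated profile $\varphi$, and a time $t>0$ such that
\[
\varphi(t,\delta t/d)=\delta t .
\]
If $y_0$ is also separated, then $N\to\infty$ may be prescribed, and $t$ lies in an interval $[1,C]$ depending only on $y_0$.
\end{proposition}

\begin{lemma}\label{catch}
If a profile satisfies $\varphi(t_0,r_0)=\delta t_0$ for some $t_0>0$ and $r_0<\infty$, then $\varphi(t,\delta t/d)=\delta t$ for some $t\in[t_0,dr_0/\delta]$.
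\end{lemma}

\begin{proof}
Put $E(t,r)=\delta t-\varphi(t,r)\ge0$ and $t_1=dr_0/\delta\ge t_0$. If the lemma fails, there is $\eps>0$ with $E(t,\delta t/d)\ge\eps$ on $[t_0,t_1]$. For almost every $r>r_0$, the function $\varphi$ is differentiable at $(t,r)$ for almost every $t$. Fix such an $r$.

For almost every $t\in[t_0,t_1]$ with $\partial_tE(t,r)>0$, Theorem~\ref{key} gives
\[
\varphi(t,\delta t/d)=\min(\delta t,\varphi(t,r))=\varphi(t,r),
\]
and so $E(t,r)\ge\eps$. Hence the Lipschitz function $\min(E(\cdot,r),\eps)$ is nonincreasing. It vanishes at $t_0$, so $E(t_1,r)=0$. Letting $r\downarrow r_0=\delta t_1/d$ gives a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{good}]
It suffices to verify the hypothesis of Lemma~\ref{catch}.

\medskip\noindent\emph{Case 1. The point $y_0$ is separated.}
Take $b=g_0$ and any $N\to\infty$. Let $O$ be a compact set with nonempty interior in the boundary of $H/K_H$, disjoint from the limit set of $\Lambda$. Let $\mathcal E$ be the set of $k$ whose ray $ka_{-\tau}o$ ends in $O$. Since $\Lambda$ acts properly discontinuously off its limit set, $O$ has a neighborhood $\tilde O$ in the compactification of $H/K_H$ that meets only finitely many of its $\Lambda$-translates.

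Suppose that $k$ and $\tilde k$ give the same point $y_1$. Then $h=g_0^{-1}\gamma_1^{-1}\tilde\gamma_1g_0$ lies in $\Lambda$. It moves $\tilde ka_{-N}o$ to within $o(N)$ of $ka_{-N}o$, because $g_1^{-1}\tilde g_1$ is small. So $h\tilde O$ meets $\tilde O$, and $h$ lies in a fixed finite set. Thus $y_1$ determines $\gamma_1$.

By separation, distinct values of $y_1$ are at distance at least $e^{-O(N)}$. So $[y_1]_{r_0}$ determines $y_1$ for some $r_0$ depending only on $y_0$. By Lemma~\ref{step}(1), $\varphi(1,r_0)=\HH(\gamma_1)=\delta$.

\medskip\noindent\emph{Case 2. The point $y_0$ is not separated.}
There is a sequence of nonzero vectors $z\in V$ such that $N=-\log|z|\to\infty$ and $g_0\exp(z)H\in\Gamma_{o(N)}y_0$. Take $b=g_0$ and $b'=g_0\exp(z)$. Let $\mathcal E=\{k:|\pi_mk^{-1}z|\ge|z|/N\}$, which has measure $1-o(1)$ by Lemma~\ref{rep}(2). Let $\varphi$ and $\varphi'$ be the profiles of $b$ and $b'$, formed with the same $k$. We claim that
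\begin{equation}\label{pair}
\delta t\le\varphi'(t,2)+\varphi(t,2)-\varphi(t,\tfrac12)\qquad\text{for }0<t\le t_*:=\tfrac1{2\lambda}.
\end{equation}

Put $v=a_{tN}k^{-1}z$, so that $|v|=e^{(\lambda t-1)N+o(N)}$ and $|v|\le e^{-N/2}$. Put $y^*=\gamma_tb'H=g_t\exp(v)H$. This point differs from $y'_t$ by a small element of $\Gamma$, so $\HH([y^*]_2)=\varphi'(t,2)$. Also $[y^*]_2$ determines $[y_t]_{1/2}$. Hence the right side of \eqref{pair} is at least $\HH([y_t]_2,[y^*]_2)$. It remains to show that this pair of cells determines $\gamma_t$.

Suppose that $k$ and $\tilde k$ give the same pair of cells. Then $\tilde g_t=g_t\exp(u)h$ with $h\in H$ small, and both $|u|$ and $|h\tilde v-v|$ are at most $e^{-2N+o(N)}$. The function $F(h'o)=\log|h'^{-1}v|$ on $H/K_H$ is $\lambda$-Lipschitz. It is also convex, since along a geodesic it is half the logarithm of a positive combination of exponentials. At the points $o_1=a_{tN}o$ and $o_2=ha_{tN}o$ we have $F\le-N+1$, while $F(o)=-N+\lambda tN+o(N)$.

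So the midpoint of $o_1$ and $o_2$ is at distance at least $tN-o(N)$ from $o$. But $o_1$ and $o_2$ are at distance at most $tN+o(N)$ from $o$. By the CAT(0) inequality they are within $o(N)$ of each other. That is, $a_{-tN}ha_{tN}$ is small. Finally
\[
\tilde\gamma_tb\tilde k=\tilde g_ta_{tN}=\gamma_tbk\,\exp(a_{-tN}u)\,(a_{-tN}ha_{tN}),
\]
so $\gamma_t^{-1}\tilde\gamma_t$ is small. This proves \eqref{pair}.

Choose $r_0>2$ such that $\varphi$ is differentiable at $(t,r_0)$ for almost every $t$. If $\partial_t\varphi(t,r_0)\ge\delta$ for almost every $t<t_*$, then $\varphi(t_*,r_0)=\delta t_*$ and we are done. Otherwise Theorem~\ref{key} applies at some $t<t_*$. By Lemma~\ref{rep}(1), $\varphi(t,r_0)\le\delta t\le d/2$, so $\varphi(t,\frac12)=\varphi(t,2)$. Then \eqref{pair} gives $\varphi'(t,2)=\delta t$, and we use $b'$.
\end{proof}

\section{From entropy to covering}\label{sec:dual}

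\begin{proposition}\label{dual}
For every $\eps>0$ there are $\eta\in(0,\frac12)$ and $c>0$ with the following property. Suppose that $bH\in\Gamma_{o(N)}y_0$ and $\varphi(t,\delta t/d)=\delta t>0$. Then for every compact $\Omega$, the bound \eqref{cover} holds with $T=(1+2\eta)tN$ for a set of indices belonging to the ultrafilter.
\end{proposition}

\begin{proof}
Put $T'=tN$ and $\varrho=e^{-\delta T'/d}$. The point $y_t$ visits at least $e^{\delta T'-o(N)}$ cells of level $\delta t/d$. For each of them choose a value $g^{(i)}$ of $g_t$, and consider
\[
S_i=g^{(i)}H_1\exp\{w\in V:|w|\le\varrho\}\subset G.
\]
Each $S_i$ has measure $\gg\varrho^d=e^{-\delta T'}$. Its image in $G/H$ lies within $e^{o(N)}\varrho$ of $g^{(i)}H$, so these sets overlap with multiplicity $e^{o(N)}$. They lie in $G_{o(N)}$, on which the projection to $\Gamma\backslash G$ has multiplicity $e^{o(N)}$. Hence the image $S$ of their union satisfies $\hat\mu(S)\ge e^{-o(N)}$.

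Let $q=\lfloor\eta T'\rfloor$. By Lemma~\ref{gap}, the complement of $SH_q$ has measure at most $e^{-c_0\eta T'+o(N)}$. Let $g$ lie in a fixed compact set, with $\Gamma g\in SH_q$. Then $g=\gamma bh\exp(w)$ with $\gamma\in\Gamma$, $h\in H_{T'+q+1}$ and $|w|\le e^{\lambda q}\varrho$. Thus $|\gamma|\le T'+q+O(1)$ and
\[
\dist(gH,\gamma bH)\ll e^{-(\delta/d-\lambda\eta)T'},\qquad\gamma bH\in\Gamma_Ty_0 .
\]
Choose $\eta$ with $(\lambda+2\delta/d)\eta<\eps$. Then the distance is at most $e^{-(\delta/d-\eps)T}$ for large $N$.

Let $\tilde\Omega$ be a compact lift of $\Omega$, thickened on the right by $H_1$. If $y\in\Omega$ belongs to the set in \eqref{cover}, then every $g\in\tilde\Omega$ above $y$ has $\Gamma g\notin SH_q$. So that set has measure $\ll e^{-c_0\eta T'+o(N)}$. We may take $c=c_0\eta/4$.
\end{proof}

\section{General theorem: full version}\label{sec:final}

\begin{theorem}\label{full}
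Let $\Gamma<G$ be any lattice and let $y_0\in G/H$ be thin.
\begin{enumerate}
\item For every $\eps>0$ there is $c>0$ such that, for every compact $\Omega$, the bound \eqref{cover} holds for arbitrarily large $T$.
\item If $y_0$ is also separated, there is $C=C(y_0)$ with the following property. For every $\eps>0$, every compact $\Omega$ and all sufficiently large $T_0$, the bound \eqref{cover} holds for some $T\in[T_0,CT_0]$.
\item $\omega(y_0,y)=\delta/d$ for almost every $y\in G/H$.
\end{enumerate}
\end{theorem}

\begin{proof}
Property (1) follows from Propositions~\ref{good} and \ref{dual}. For (2), apply the same propositions with $N$ running through a sequence of values of $T_0$ for which the conclusion fails. This gives a contradiction.

By (1), almost every $y\in\Omega$ lies within $e^{-(\delta/d-\eps)T}$ of $\Gamma_Ty_0$ for an unbounded set of $T$. If $y\notin\Gamma y_0$, this requires infinitely many $\gamma$, so $\omega(y_0,y)\ge\delta/d-\eps$. The bound $\omega(y_0,y)\le\delta/d$ for almost every $y$ follows from \eqref{pigeon} and the Borel--Cantelli lemma.
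\end{proof}

\begin{proof}[Proof of Theorem~\ref{simple}]
A discrete subgroup of $H$ with full limit set is Zariski dense. Indeed, a subgroup that is not Zariski dense preserves a boundary point or a proper totally geodesic subspace of $H/K_H$. So if $y_0$ is not thin, then $\Gamma\cap g_0Hg_0^{-1}$ is Zariski dense in $g_0Hg_0^{-1}$.

If $\Gamma$ is arithmetic, this intersection is then a lattice in $g_0Hg_0^{-1}$ by the theorem of Borel and Harish-Chandra. The orbit $\Gamma g_0H$ is closed, and $\Gamma y_0$ is discrete.

For general $\Gamma$, some finitely generated subgroup of the intersection is already Zariski dense, and it determines $g_0Hg_0^{-1}$. Since $H$ has finite index in its normalizer, only countably many points fail to be thin. Now apply Theorem~\ref{full}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{circles} and \ref{forms}]
If $\gamma y_0$ lies in a compact set, then $\gamma=ghg_0^{-1}$ with $g$ bounded and $h\in H$. Hence $|\gamma|=|h|+O(1)$ and $\|\gamma\|\asymp\|\gamma^{-1}\|\asymp\|h\|$.

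For circles, $\delta=1$, $d=3$ and $\|h\|\asymp e^{|h|/2}$. So Theorem~\ref{circles} follows from Theorem~\ref{simple}.

For forms, take $G=\SL_n(\R)$ and $H=\SO(Q_0)^\circ$ with $Q_0=x_1^2+\dots+x_{n-1}^2-x_n^2$. Here $\delta=n-2$, $d=(n-1)(n+2)/2$ and $\|h\|\asymp e^{|h|}$. The map $gH\mapsto Q_0\circ g^{-1}$ is a double cover of the space of forms with the signature and determinant of $Q_0$. After scaling, $Q$ corresponds to some $y_0$. If $y_0$ were not thin, the forms invariant under its stabilizer in $\SL_n(\Z)$ would be the multiples of $Q$. They are cut out by rational linear equations, so $Q$ would not be irrational. Now apply Theorem~\ref{full}(3).
\end{proof}

\begin{remark}
If $Q$ has algebraic coefficients, Liouville's inequality gives $\|Q\circ\gamma-Q\|\gg\|\gamma\|^{-C}$ whenever the left side is nonzero. So $y_0$ is separated, and Theorem~\ref{full}(2) applies.
\end{remark}

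\begin{proof}[Proof of Theorem~\ref{oppenheim}]
The form $Q$ has a nondegenerate indefinite irrational restriction to some rational subspace of dimension three; see \cite{Bor95}. So we may assume $n=3$. After scaling, $Q$ corresponds to a thin point $y_0$ as above, with $\delta/d=1/5$. A negative scaling reverses the sign of $Q(v)-\xi$. The argument below works equally for either sign.

Fix a compact set $\mathcal K\subset G$ of positive measure, and a small $\eps>0$. Let $T$ be large and satisfy \eqref{cover} for $\Omega=\mathcal KH/H$. Put $\eta=e^{-(1/15-\eps)T}$ and
\[
\mathcal A=\{x\in\R^3:\eta<Q_0(x)-\xi<2\eta,\ \|x\|\le T/\eta\}.
\]
The volume of $\mathcal A$ is $\gg T$. By the random Minkowski theorem of Athreya and Margulis \cite{AM09}, a random unimodular lattice misses $\mathcal A$ with probability $O(1/\mathrm{vol}\,\mathcal A)$. We use this as in \cite{AM18}.

For large $T$ there is therefore $g\in\mathcal K$ such that $g^{-1}\Z^3$ meets $\mathcal A$ and $gH$ lies outside the set in \eqref{cover}. Put $Q'=Q_0\circ g^{-1}$. We obtain $u\in\Z^3$ and $\gamma\in\SL_3(\Z)$ with
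\[
\eta<Q'(u)-\xi<2\eta,\quad\|u\|\ll T/\eta,\quad\|Q\circ\gamma^{-1}-Q'\|\ll e^{-(1/5-\eps)T},\quad\|\gamma^{-1}\|\ll e^T .
\]
Let $v=\gamma^{-1}u$. Then
\[
|Q(v)-Q'(u)|\ll T^2e^{-(1/15+\eps)T}=o(\eta).
\]
After shrinking the interval $(\eta,2\eta)$ by this error, we get $0<Q(v)-\xi<3\eta$. Also $\|v\|\le e^{16T/15}$ for large $T$. Hence $0<Q(v)-\xi<\|v\|^{-1/16+\eps}$. As $T$ can be arbitrarily large, $Q(v)-\xi$ takes arbitrarily small positive values, so there are infinitely many such $v$.
\end{proof}

\begin{thebibliography}{BGHM22}

\bibitem[AM09]{AM09} J. Athreya and G. Margulis, \emph{Logarithm laws for unipotent flows, I}, J. Mod. Dyn. 3 (2009).

\bibitem[AM18]{AM18} J. Athreya and G. Margulis, \emph{Values of random polynomials at integer points}, J. Mod. Dyn. 12 (2018).

\bibitem[BC10]{BC10} B. Bekka and Y. Cornulier, \emph{A spectral gap property for subgroups of finite covolume in Lie groups}, Colloq. Math. 118 (2010).

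\bibitem[BH24]{BH24} T. B\'enard and W. He, \emph{Multislicing and effective equidistribution for random walks on some homogeneous spaces}, arXiv:2409.03300.

\bibitem[BH25]{BH25} T. B\'enard and W. He, \emph{Effective equidistribution of random walks on simple homogeneous spaces}, arXiv:2511.13512.

\bibitem[Bor95]{Bor95} A. Borel, \emph{Values of indefinite quadratic forms at integral points and flows on spaces of lattices}, Bull. Amer. Math. Soc. 32 (1995).

\bibitem[Bou10]{Bou10} J. Bourgain, \emph{The discretized sum-product and projection theorems}, J. Anal. Math. 112 (2010).

\bibitem[BGHM22]{BGHM22} P. Buterus, F. G\"otze, T. Hille and G. Margulis, \emph{Distribution of values of quadratic forms at integral points}, Invent. Math. 227 (2022).

\bibitem[CCW99]{CCW99} A. Carbery, M. Christ and J. Wright, \emph{Multidimensional van der Corput and sublevel set estimates}, J. Amer. Math. Soc. 12 (1999).

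\bibitem[DM93]{DM93} S. G. Dani and G. Margulis, \emph{Limit distributions of orbits of unipotent flows and values of quadratic forms}, Adv. Soviet Math. 16 (1993).

\bibitem[GGN18]{GGN18} A. Ghosh, A. Gorodnik and A. Nevo, \emph{Best possible rates of distribution of dense lattice orbits in homogeneous spaces}, J. Reine Angew. Math. 745 (2018).

\bibitem[GK18]{GK18} A. Ghosh and D. Kelmer, \emph{A quantitative Oppenheim theorem for generic ternary quadratic forms}, J. Mod. Dyn. 12 (2018).

\bibitem[GW07]{GW07} A. Gorodnik and B. Weiss, \emph{Distribution of lattice orbits on homogeneous varieties}, Geom. Funct. Anal. 17 (2007).

\bibitem[GGMT25]{GGMT25} W. T. Gowers, B. Green, F. Manners and T. Tao, \emph{On a conjecture of Marton}, Ann. of Math. 201 (2025).

\bibitem[He20]{He20} W. He, \emph{Orthogonal projections of discretized sets}, J. Fractal Geom. 7 (2020).

\bibitem[Hoc14]{Hoc14} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. 180 (2014).

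\bibitem[KV83]{KV83} V. Kaimanovich and A. Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. 11 (1983).

\bibitem[Lin25]{Lin25} Z. Lin, \emph{Polynomially effective equidistribution for certain unipotent subgroups in quotients of perfect Lie groups}, arXiv:2511.15696.

\bibitem[LS24]{LS24} Z. Lin and P. Sarkar, \emph{Finitary estimates for the distribution of lattice orbits in homogeneous spaces I: Riemannian metric}, arXiv:2403.01041.

\bibitem[LMW26]{LMW} E. Lindenstrauss, A. Mohammadi and Z. Wang, \emph{Effective equidistribution for some one parameter unipotent flows}, Ann. of Math. 204 (2026).

\bibitem[LMWY25]{LMWY25} E. Lindenstrauss, A. Mohammadi, Z. Wang and L. Yang, \emph{Effective equidistribution in rank 2 homogeneous spaces and values of quadratic forms}, arXiv:2503.21064.

\bibitem[Sha00]{Sha00} Y. Shalom, \emph{Explicit Kazhdan constants for representations of semisimple and arithmetic groups}, Ann. Inst. Fourier 50 (2000).

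\bibitem[Tao10]{Tao10} T. Tao, \emph{Sumset and inverse sumset theory for Shannon entropy}, Combin. Probab. Comput. 19 (2010).

\end{thebibliography}

\end{document}
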